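\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{maintheorem}{Theorem \ref{main}}
\newtheorem*{maincorollary}{Corollary \ref{corT}}
\newtheorem*{refltheorem}{Theorem \ref{reflexive}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{Coarse embeddings into stable and superstable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

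\begin{abstract}
Raynaud proved in 1983 that an infinite-dimensional Banach space which uniformly embeds into a superstable Banach space contains some $\ell_p$. For coarse embeddings, Braga and Swift obtained an $\ell_p$ spreading model. We obtain an isomorphic copy of $\ell_p$, which solves a problem of Kalton. In particular, neither Tsirelson's space nor any of its convexifications coarsely embeds into a superstable space. The result holds for superstable metric targets as well. It fails for stable metric targets: we show that every separable reflexive Banach space is bi-Lipschitz equivalent to a stable metric space. This solves the separable case of a second problem of Kalton.
\end{abstract}

\maketitle

\section{Introduction.}\label{SecIntro}

J.-L. Krivine and B. Maurey found in \cite{KM} a condition on the distance of a Banach space which forces it to contain a classical sequence space. A metric space $(M,d)$ is \emph{stable} when
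\[\lim_{i,\cU}\lim_{j,\cV}d(x_i,y_j)=\lim_{j,\cV}\lim_{i,\cU}d(x_i,y_j)\]
holds for every choice of bounded sequences $(x_i)_i$, $(y_j)_j$ in $M$ and of nonprincipal ultrafilters $\cU$, $\cV$ on $\N$. Their theorem says that an infinite-dimensional Banach space whose norm induces a stable metric contains almost isometric copies of some $\ell_p$, with $1\leq p<\infty$.

To discuss nonlinear versions of this theorem, we attach three moduli to a map $f\colon (M,d)\to (N,\partial)$:
\begin{align*}
\omega_f(t)&=\sup\{\partial(f(x),f(y))\mid d(x,y)\leq t\},\\
\rho_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)\geq t\},\\
\overline{\rho}_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)=t\}.
\end{align*}
The map is a \emph{uniform embedding} when $\omega_f$ tends to $0$ at $0$ and $\rho_f$ is positive on $(0,\infty)$. It is a \emph{coarse embedding} when $\omega_f$ is finite everywhere and $\rho_f$ tends to infinity. A metric $d$ on a Banach space $X$ is \emph{uniformly} (resp. \emph{coarsely}) \emph{equivalent to the norm} when $\mathrm{Id}\colon (X,\|\cdot\|)\to(X,d)$ is a uniform (resp. coarse) embedding. Finally, a Banach space $Y$ is \emph{superstable} when all spaces finitely representable in $Y$ are stable. This class was introduced in \cite{Raynaud}, where the next result appears.

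\begin{thm}\textbf{(Y. Raynaud, 1983)}
An infinite-dimensional Banach space which uniformly embeds into a superstable Banach space has a subspace isomorphic to $\ell_p$, for some $p\in[1,\infty)$.
\end{thm}

N. Kalton asked about the coarse counterpart in \cite[Problem 6.6]{Kalton}.

\begin{problem}\label{ProbK1}
Does Raynaud's theorem remain true for coarse embeddings?
\end{problem}

The best result on this problem that we know of is \cite[Theorem 1.4]{BS}.

\begin{thm}\label{ThmBS}\textbf{(B. M. Braga and A. Swift, 2017)}
An infinite-dimensional Banach space which coarsely embeds into a superstable Banach space has a spreading model isomorphic to $\ell_p$, for some $p\in[1,\infty)$.
\end{thm}

We answer Problem \ref{ProbK1} in the affirmative.

\begin{thm}\label{main}
An infinite-dimensional Banach space which coarsely embeds into a superstable Banach space has a subspace isomorphic to $\ell_p$, for some $p\in[1,\infty)$.
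\end{thm}

Let $T=T^{(1)}$ be Tsirelson's space in the form given by T. Figiel and W. B. Johnson \cite{FJ}, and let $T^{(p)}$ be its $p$-convexification. Since $T^{(p)}$ has an $\ell_p$ spreading model, Theorem \ref{ThmBS} gives no information about it. The next corollary answers the question with which \cite{BS} ends.

\begin{cor}\label{corT}
None of the spaces $T^{(p)}$, $1\leq p<\infty$, coarsely embeds into a superstable Banach space. Moreover, there is a uniformly convex space with no such embedding.
\end{cor}

Braga and Swift develop Raynaud's theory of types for a pseudometric which may be discontinuous, and the discontinuity leaves an additive error in their estimates. Our approach is to remove the discontinuity first, so that Raynaud's work applies as it stands. No linear structure on the target is needed for this. Call a metric space $(M,d)$ \emph{superstable} if, for every $c>0$, all ultrapowers of $(M,\min\{d,c\})$ are stable. For Banach spaces this agrees with the definition above (Proposition \ref{agree}). Theorem \ref{main} is a special case of the following.

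\begin{thm}\label{equiv}
For an infinite-dimensional Banach space $X$, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ coarsely embeds into a superstable metric space.
\item $X$ uniformly embeds into a superstable metric space.
\item There is a map $f$ from $X$ into a superstable metric space such that
\[\sup_{t>0}\overline{\rho}_f(t)>2\inf_{t>0}\omega_f(t).\]
\item $X$ carries a translation-invariant superstable metric which is both uniformly and coarsely equivalent to the norm.
\end{enumerate}
If these conditions hold, every infinite-dimensional closed subspace of $X$ contains an isomorphic copy of $\ell_p$, for some $p\in[1,\infty)$.
\end{thm}

Condition (iii) holds for coarse solvent maps and for uniformly continuous almost uncollapsed maps, the two weak kinds of embedding considered in \cite[Section 3]{BS}. For an earlier result on uniformly continuous maps in this direction, see \cite[Theorem 54]{Rosendal}.

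It is natural to ask whether stability of the target would be enough. This leads to two further questions of Kalton \cite[Problems 6.1 and 6.2]{Kalton}. He had shown that each stable metric space admits a simultaneously coarse and uniform embedding into a reflexive Banach space \cite[Theorem 2.1]{Kalton}, and he asked about the converse.

\begin{problem}\label{ProbK2}
Let $X$ be a (separable) reflexive Banach space. Is there a coarse, or a uniform, embedding of $X$ into a stable metric space? If $X$ is separable, is there at least a uniform embedding of its unit ball into such a space?
\end{problem}

F. Baudier introduced upper stability in \cite{Baudier} as a possible obstruction. Baudier, Th. Schlumprecht and A. Zs\'ak then showed that all reflexive spaces are upper stable \cite{BSZ}. The questions are listed as open in the recent book \cite{BL}. For separable spaces they all have a positive answer, even with bi-Lipschitz embeddings.

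\begin{thm}\label{reflexive}
Every separable reflexive Banach space is bi-Lipschitz equivalent to a stable metric space.
\end{thm}

Applied to $T$, this shows that the last assertion of Theorem \ref{equiv} fails for embeddings into stable metric spaces. Together with Kalton's theorem, it also gives the following.

\begin{cor}\label{corRefl}
A separable metric space coarsely (resp. uniformly) embeds into a stable metric space if and only if it coarsely (resp. uniformly) embeds into a reflexive Banach space.
\end{cor}

The paper is arranged as follows. Section \ref{SecPrelim} states the results we quote and proves some permanence properties of superstability. In Section \ref{SecCont}, we average an arbitrary map twice, first to gain translation invariance and then to gain uniform continuity. The second averaging (Theorem \ref{regular}) is the step which takes us beyond \cite{BS}. In Section \ref{SecMetric}, we turn the resulting function into a metric, and we prove Theorems \ref{equiv} and \ref{main}. Section \ref{SecRefl} contains the proof of Theorem \ref{reflexive} and two open problems. It does not depend on Sections \ref{SecCont} and \ref{SecMetric}.

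\section{Preliminaries.}\label{SecPrelim}

Banach spaces are real, and $B_X$ is the closed unit ball of $X$. The letters $\cU$, $\cV$ and $\cW$ always stand for nonprincipal ultrafilters on $\N=\{1,2,\ldots\}$.

\subsection{Quoted results.} We use Krein's theorem, which says that the closed convex hull of a relatively weakly compact subset of a Banach space is weakly compact. We also use the Markov--Kakutani theorem: a commuting family of continuous affine self-maps of a nonempty compact convex subset of a Hausdorff locally convex space has a common fixed point. The two deeper results that we need are \cite[Th\'eor\`eme 4.1]{Raynaud} and the reflexive embedding theorem of \cite{Zippin}.

\begin{thm}\label{ThmRaynaud}\textbf{(Y. Raynaud, 1983)}
Let $X$ be a separable infinite-dimensional Banach space with a translation-invariant stable metric which is uniformly equivalent to the norm. Then $X$ has a subspace isomorphic to $\ell_p$, for some $p\in[1,\infty)$.
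\end{thm}

\begin{thm}\label{ThmZippin}\textbf{(M. Zippin, 1988)}
Every separable reflexive Banach space is isomorphic to a subspace of a reflexive Banach space with a Schauder basis.
\end{thm}

\subsection{Stable and superstable kernels.} A \emph{kernel} is a bounded function $k\colon A\times B\to\R$, where $A$ and $B$ are sets. It is \emph{stable} if
\[\lim_{i,\cU}\lim_{j,\cV}k(a_i,b_j)=\lim_{j,\cV}\lim_{i,\cU}k(a_i,b_j)\]
for all sequences $(a_i)_i$ in $A$ and $(b_j)_j$ in $B$, and all $\cU$ and $\cV$. A kernel on $\N\times\N$ is called a \emph{matrix}. For a matrix it suffices to test $a_i=i$ and $b_j=j$. Indeed, one can pass to the image ultrafilters, and the identity is trivial if one of these is principal.

Grothendieck's double limit criterion \cite{Groth} says that $k$ is stable if and only if $\{k(a,\cdot)\mid a\in A\}$ is relatively weakly compact in $\ell_\infty(B)$. Applying this criterion and Krein's theorem in each variable in turn, we see that if $k$ is stable, then so is the kernel
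\begin{equation}\label{bilinear}
(\alpha,\beta)\mapsto\sum_{a,b}\alpha(a)\beta(b)k(a,b),
\end{equation}
where $\alpha$ and $\beta$ range over the finitely supported probability measures on $A$ and $B$.

\begin{defi}
The \emph{matrices of} a kernel $k$ are those of the form $(k(a_i,b_j))_{i,j}$. Let $\cM(k)$ be the closure of the set of these matrices in the product topology of $\R^{\N\times\N}$. We call $k$ \emph{superstable} if every element of $\cM(k)$ is stable.
\end{defi}

The set $\cM(k)$ is compact and metrizable. It consists exactly of the matrices
\begin{equation}\label{star}
k^*_{ij}=\lim_{s,\cW}k(a_i^s,b_j^s),\qquad\text{where } a_i^s\in A \text{ and } b_j^s\in B.
\end{equation}
In particular, a metric space $(M,d)$ is superstable if and only if the kernel $\min\{d,c\}$ is superstable for each $c>0$. Taking $c$ large shows that superstable metric spaces are stable.

\begin{lemma}\label{operations}
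The class of stable kernels and the class of superstable kernels are each closed under the following operations:
\begin{enumerate}[(i)]
\item passing from $k$ to $k(u(\cdot),v(\cdot))$, for arbitrary maps $u\colon A'\to A$ and $v\colon B'\to B$;
\item passing from kernels $k_1,\ldots,k_n$ on $A\times B$ to $F(k_1,\ldots,k_n)$, for continuous $F\colon\R^n\to\R$;
\item taking uniform limits.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), each matrix of the new kernel is a matrix of $k$. Limits along ultrafilters commute with continuous functions of finitely many bounded variables, and with uniform limits. This gives (ii) and (iii) for stable kernels. For the same reason, once $(a_i^s)$, $(b_j^s)$ and $\cW$ are fixed, the map $k\mapsto k^*$ of \eqref{star} commutes with both operations. So the superstable case follows from the stable one.
\end{proof}

Pointwise limits of stable kernels need not be stable. The next lemma is the substitute, and it is the place where superstability is needed. It is a form of the known principle that stability survives integration (compare the results on $L_p$-spaces in \cite{KM,Raynaud} and on randomizations in \cite{BK}).

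\begin{lemma}\label{convex}
Let $k$ be a superstable kernel. If all matrices of a kernel $k'$ lie in the closed convex hull of $\cM(k)$ in $\R^{\N\times\N}$, then $k'$ is superstable.
\end{lemma}

\begin{proof}
Let $m\in\cM(k')$. Then $m$ lies in the closed convex hull of the compact set $\cM(k)$. Hence there is a Borel probability measure $\mu$ on $\cM(k)$ with $m_{ij}=\int\xi_{ij}\,d\mu$ for all $i,j$, where $\xi_{ij}(w)=w_{ij}$. Fix $\cU$ and $\cV$, and take the following weak limits in $L_2(\mu)$:
\[\eta_i=\lim_{j,\cV}\xi_{ij},\qquad \eta=\lim_{i,\cU}\eta_i,\qquad \zeta_j=\lim_{i,\cU}\xi_{ij},\qquad \zeta=\lim_{j,\cV}\zeta_j.\]
The two iterated limits of $m$ are $\int\eta\,d\mu$ and $\int\zeta\,d\mu$. So it is enough to show that $\eta=\zeta$ almost everywhere.

For each $n$, Mazur's theorem in $L_2(\mu)^{n+1}$ provides finitely supported probability measures $\alpha_n$ and $\beta_n$ on $\N$ such that all the functions
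\begin{align*}
&\sum_j\beta_n(j)\xi_{ij}-\eta_i\quad(i\leq n), &&\sum_j\beta_n(j)\zeta_j-\zeta,\\
&\sum_i\alpha_n(i)\xi_{ij}-\zeta_j\quad(j\leq n), &&\sum_i\alpha_n(i)\eta_i-\eta
\end{align*}
have norm at most $2^{-n}$. These bounds are summable. Therefore, outside a single null set, each of these countably many sequences tends to $0$ pointwise as $n\to\infty$. For $w$ outside that null set,
\[\lim_r\lim_s\sum_{i,j}\alpha_r(i)\beta_s(j)w_{ij}=\eta(w)\quad\text{and}\quad\lim_s\lim_r\sum_{i,j}\alpha_r(i)\beta_s(j)w_{ij}=\zeta(w).\]
The matrix $w$ is stable, so its extension \eqref{bilinear} is stable. Thus $\eta(w)=\zeta(w)$.
\end{proof}

\subsection{Truncations.} Stability of a metric concerns bounded sequences, while stability of a kernel concerns all sequences. The following lemma connects the two (a similar point is treated in \cite[Section 3]{BBF}).

\begin{lemma}\label{local}
Let $a_i^s$ and $b_j^s$ be points of a pseudometric space $(M,d)$, and put
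\[\delta_{ij}=\lim_{s,\cW}d(a_i^s,b_j^s)\in[0,\infty].\]
Let $c>0$. If one of $\lim_{i,\cU}\lim_{j,\cV}\delta_{ij}$ and $\lim_{j,\cV}\lim_{i,\cU}\delta_{ij}$ is less than $c$, then there are $I\in\cU$ and $J\in\cV$ such that $\delta_{ij}<3c$ on $I\times J$.
\end{lemma}

\begin{proof}
By symmetry, assume that the first limit is less than $c$. Then the set $I=\{i\mid\lim_{j,\cV}\delta_{ij}<c\}$ belongs to $\cU$. Fix $i_0\in I$ and let $J=\{j\mid\delta_{i_0j}<c\}\in\cV$. Given $i\in I$ and $j\in J$, choose $j'\in J$ with $\delta_{ij'}<c$. Then $\delta_{ij}\leq\delta_{ij'}+\delta_{i_0j'}+\delta_{i_0j}<3c$.
\end{proof}

\begin{prop}\label{agree}
A Banach space $Y$ is superstable as a Banach space if and only if it is superstable as a metric space.
\end{prop}

\begin{proof}
Let $Y$ be a superstable Banach space and let $c>0$. Let $\delta$ be as in Lemma \ref{local}, with $M=Y$. We must show that the two iterated limits of $\min\{\delta_{ij},c\}$ agree. If both iterated limits of $\delta$ are at least $c$, this is clear. Otherwise, take $I$ and $J$ from Lemma \ref{local} and fix $i_0\in I$. For $i\in I$ and $j\in J$, we have
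\[\lim_{s,\cW}\|a_i^s-a_{i_0}^s\|<6c\quad\text{and}\quad\lim_{s,\cW}\|b_j^s-a_{i_0}^s\|<3c.\]
So the sequences $(a_i^s-a_{i_0}^s)_s$ and $(b_j^s-a_{i_0}^s)_s$ define bounded families $(a_i)_{i\in I}$ and $(b_j)_{j\in J}$ in the ultrapower $Y^{\N}/\cW$, with $\|a_i-b_j\|=\delta_{ij}$. This ultrapower is finitely representable in $Y$, hence stable, and the iterated limits agree.

Conversely, let $(a_i)_i$ and $(b_j)_j$ be bounded sequences in a space finitely representable in $Y$. For large $c$, the matrix $(\|a_i-b_j\|)_{i,j}$ is a pointwise limit of matrices of the kernel $\min\{\|x-y\|,c\}$ on $Y\times Y$. It is therefore stable if $Y$ is a superstable metric space.
\end{proof}

\section{Making invariant functions continuous.}\label{SecCont}

In this section, we replace an arbitrary map into a superstable space by a uniformly continuous scalar function which keeps track of its moduli. A bounded function $g$ on a Banach space $X$ is called \emph{stable} (resp. \emph{superstable}) if the kernel $g(x-y)$ is stable (resp. superstable). By Lemma \ref{operations}(i), one may equally use the kernel $g(x+y)$. No continuity or measurability of $g$ is assumed.

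The first step is the averaging argument of \cite[Theorem 3.1]{BS}. Lemma \ref{convex} allows us to carry it out for metric targets.

\begin{prop}\label{invariant}
Let $f$ be a map from a Banach space $X$ into a superstable metric space $(M,d)$, and let $c>0$. There is a superstable function $\varphi\colon X\to[0,c]$ such that $\varphi(0)=0$ and, for all $x,y\in X$,
\[\varphi(x)\geq\min\{c,\overline{\rho}_f(\|x\|)\}\quad\text{and}\quad|\varphi(x)-\varphi(y)|\leq\omega_f(\|x-y\|).\]
\end{prop}

\begin{proof}
For $z\in X$, let $k_z(x,y)=\min\{c,d(f(x+z),f(y+z))\}$. Let $C$ be the closed convex hull of $\{k_z\mid z\in X\}$ in the compact space $[0,c]^{X\times X}$. Every $D\in C$ is a pseudometric satisfying
\[\min\{c,\overline{\rho}_f(\|x-y\|)\}\leq D(x,y)\leq\omega_f(\|x-y\|),\]
since these conditions are closed and convex and hold for each $k_z$. For fixed sequences $(x_i)_i$ and $(y_j)_j$, the map $D\mapsto(D(x_i,y_j))_{i,j}$ is affine and continuous, and it sends each $k_z$ into $\cM(\min\{d,c\})$. By Lemma \ref{convex}, every $D\in C$ is superstable.

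The maps $D\mapsto D(\cdot+z,\cdot+z)$ are commuting continuous affine self-maps of $C$. Let $D$ be a common fixed point and put $\varphi(x)=D(x,0)$. Then $\varphi(x-y)=D(x,y)$ and $|\varphi(x)-\varphi(y)|\leq D(x,y)$, so $\varphi$ has all the required properties.
\end{proof}

For $h\in X$, let $\tau_h$ be the isometry of $\ell_\infty(X)$ given by $\tau_hg(x)=g(x+h)$. By Grothendieck's criterion, $g$ is stable exactly when $\{\tau_hg\mid h\in X\}$ is relatively weakly compact. In other words, the stable functions are the weakly almost periodic functions on the discrete group $X$.

The idea of extracting a continuous part from a discontinuous weakly almost periodic representation goes back to K. de Leeuw and I. Glicksberg \cite{dLG}. For the passage from weak to norm continuity, compare \cite{Megrel}. We give a direct proof of the statement that we need.

\begin{thm}\label{regular}
Let $\varphi$ be a stable function on a Banach space $X$, and let $\eps>0$. Then the set
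\[K=\overline{\mathrm{conv}}^{\|\cdot\|_\infty}\{\tau_h\varphi\mid\|h\|<\eps\}\subseteq\ell_\infty(X)\]
contains a uniformly continuous function.
\end{thm}

\begin{proof}
The set $K$ is weakly compact by Krein's theorem, and its elements are stable by Lemma \ref{operations}. To each norm-null sequence $(h_i)_i$ in $X$ and each $\cU$, associate the operator
\[Sg(x)=\lim_{i,\cU}g(x+h_i),\qquad g\in\ell_\infty(X).\]
It is a linear contraction, so it is weakly continuous. If $g$ is stable, then $(\tau_{h_i}g)_i$ has a weak limit along $\cU$, and evaluating at points shows that this limit is $Sg$.

If $\|h\|<\eps$, then $\|h+h_i\|<\eps$ for large $i$. Hence $S\tau_h\varphi$, the weak limit of $(\tau_{h+h_i}\varphi)_i$ along $\cU$, belongs to $K$. It follows that $S(K)\subseteq K$. If $S'$ is associated to $(h'_j)_j$ and $\cV$, then the stability of $g\in K$ gives
\[SS'g(x)=\lim_{i,\cU}\lim_{j,\cV}g(x+h_i+h_j')=\lim_{j,\cV}\lim_{i,\cU}g(x+h_i+h_j')=S'Sg(x).\]
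By the Markov--Kakutani theorem, some $\psi\in K$ is fixed by all these operators. Thus, whenever $h_i\to0$, the sequence $(\tau_{h_i}\psi)_i$ converges weakly to $\psi$ along every $\cU$, and so it converges weakly to $\psi$. Translating, we see that the map $h\mapsto\tau_h\psi$ is norm-to-weak continuous on $X$.

It remains to prove that $\|\tau_{h_i}\psi-\psi\|_\infty\to0$ for each null sequence $(h_i)_i$. Let $Z$ be the closed linear span of such a sequence, and let $Z_0$ be a countable dense subset of $Z$. By weak continuity, the orbit $\{\tau_h\psi\mid h\in Z\}$ lies in the closed linear span of $\{\tau_h\psi\mid h\in Z_0\}$. So the orbit is norm separable. Choose $z_n\in Z$ such that $(\tau_{z_n}\psi)_n$ is norm dense in it.

Fix $r>0$ and put
\[F=\{h\in Z\mid\|\tau_h\psi-\psi\|_\infty\leq r\}.\]
This set is closed, because the norm is weakly lower semicontinuous. Since translations are isometries, $Z=\bigcup_n(z_n+F)$. By Baire's theorem, $F$ has nonempty interior in $Z$, so $F-F$ is a neighborhood of $0$ in $Z$. For $h\in F-F$ we have $\|\tau_h\psi-\psi\|_\infty\leq2r$. Hence $\limsup_i\|\tau_{h_i}\psi-\psi\|_\infty\leq2r$, and $r$ was arbitrary.
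\end{proof}

\begin{cor}\label{continuous}
Let $f$ be a map from a Banach space $X$ into a superstable metric space. Let $c,\eps>0$, and assume that $\omega_f(\eps)<\infty$. Then there is a uniformly continuous superstable function $\psi$ on $X$ such that
\[\psi(0)\leq\omega_f(\eps)\quad\text{and}\quad\psi(x)\geq\min\{c,\overline{\rho}_f(\|x\|)\}-\omega_f(\eps)\ \text{ for all }x\in X.\]
\end{cor}

\begin{proof}
Apply Theorem \ref{regular} to the function $\varphi$ of Proposition \ref{invariant}. Every $\psi\in K$ is superstable by Lemma \ref{operations}, and it satisfies $\|\psi-\varphi\|_\infty\leq\omega_f(\eps)$.
\end{proof}

\section{Invariant metrics and copies of $\ell_p$.}\label{SecMetric}

The function given by Corollary \ref{continuous} need not vanish at the origin, and it need not distinguish nearby points. We now use the dilations of $X$ to build a metric out of it. The first lemma puts the function in a normal form.

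\begin{lemma}\label{bump}
Suppose that $X$ satisfies condition (iii) of Theorem \ref{equiv}. Then there is an even, uniformly continuous, superstable function $\phi\colon X\to[0,1]$ such that $\phi(0)=0$ and $\phi(x)=1$ whenever $\|x\|\geq1$.
\end{lemma}

\begin{proof}
After composing $f$ with a dilation of $X$, we may assume that $c=\overline{\rho}_f(1)$ and $a=\omega_f(\eps)$ satisfy $c>2a$, for some $\eps>0$. Let $\psi$ be given by Corollary \ref{continuous}. For $\|x\|=1$ we have
\[\psi(0)\leq a<c/2<c-a\leq\psi(x).\]
By uniform continuity, there is $\lambda>1$ such that $\psi(x)\geq c/2$ whenever $1\leq\|x\|\leq\lambda$. Choose a Lipschitz function $\theta\colon\R\to[0,1]$ which equals $0$ on $(-\infty,a]$ and $1$ on $[c/2,\infty)$. Choose $L\in\N$ with $\lambda^L\geq6$, and set
\[\chi(x)=\max_{0\leq n<L}\max\big\{\theta(\psi(\lambda^{-n}x)),\theta(\psi(-\lambda^{-n}x))\big\}.\]
This function is even and uniformly continuous, and it is superstable by Lemma \ref{operations}. Moreover, $\chi(0)=0$, and $\chi(x)=1$ for $1\leq\|x\|\leq6$.

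Let $\phi$ be equal to $\chi$ on $B_X$ and to $1$ elsewhere. Then $\phi=\chi$ on $6B_X$. Two points at distance at most $1$ are either both in $6B_X$ or both outside $B_X$, so $\phi$ is uniformly continuous.

To check superstability, let $m_{ij}=\lim_{s,\cW}\phi(x_i^s-y_j^s)$ and $\delta_{ij}=\lim_{s,\cW}\|x_i^s-y_j^s\|$, and fix $\cU$ and $\cV$. Note that $m_{ij}=1$ whenever $\delta_{ij}>1$. So, if both iterated limits of $\delta$ are at least $2$, then both iterated limits of $m$ equal $1$. Otherwise, Lemma \ref{local} gives $I\in\cU$ and $J\in\cV$ with $\delta_{ij}<6$ on $I\times J$. On this set, $m_{ij}=\lim_{s,\cW}\chi(x_i^s-y_j^s)$. The iterated limits of $m$ then agree because $\chi$ is superstable.
\end{proof}

I. Ben Yaacov, A. Berenstein and S. Ferri showed in \cite{BBF} how to obtain a stable metric on a group from continuous weakly almost periodic functions which generate its topology. The first half of the next proof is a variant of their construction. The second half is the familiar device of summing dilates, as used for instance in \cite{Rosendal}.

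\begin{lemma}\label{metric}
If a Banach space $X$ carries a function $\phi$ as in Lemma \ref{bump}, then it carries a translation-invariant superstable metric which is both uniformly and coarsely equivalent to the norm.
\end{lemma}

\begin{proof}
Choose $1=r_0>r_1>\cdots$ tending to $0$ such that $\omega_\phi(r_{n+1}/r_n)\leq2^{-n-2}$ for all $n\geq0$. Define
\[\nu(x)=\sup_{n\geq0}2^{-n}\phi(x/r_n).\]
This supremum is the uniform limit of the corresponding finite maxima. So $\nu\colon X\to[0,1]$ is even, uniformly continuous and superstable. Also, $\nu(0)=0$ and
\begin{equation}\label{lower}
\nu(x)\geq2^{-n}\quad\text{whenever }\|x\|\geq r_n.
\end{equation}

\noindent\textbf{Claim:} $\nu(x+y)\leq\nu(x)+\nu(y)$ for all $x,y\in X$.\smallskip

We may assume that $0<\|y\|\leq\|x\|$. Let $m\geq0$ be least with $\|y\|\geq r_m$. By \eqref{lower}, both $\nu(x)$ and $\nu(y)$ are at least $2^{-m}$. If $n\geq m-1$, then
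\[2^{-n}\phi((x+y)/r_n)\leq2^{-m+1}\leq\nu(x)+\nu(y).\]
If $0\leq n\leq m-2$, then $\|y\|/r_n<r_{m-1}/r_{m-2}$, and therefore
\[2^{-n}\phi((x+y)/r_n)\leq\nu(x)+\omega_\phi(r_{m-1}/r_{m-2})\leq\nu(x)+2^{-m}\leq\nu(x)+\nu(y).\]
This proves the claim.\smallskip

Next, choose $1=R_0\leq R_1\leq\cdots$ such that $\omega_\nu(n/R_n)\leq2^{-n}$, and put
\[\partial(x,y)=\sum_{n=0}^\infty\nu\Big(\frac{x-y}{R_n}\Big).\]
If $\|x-y\|\leq t\leq n$, the term of index $n$ is at most $2^{-n}$. So the series converges uniformly on each set $\{(x,y)\mid\|x-y\|\leq t\}$. By the claim and \eqref{lower}, $\partial$ is a translation-invariant metric.

Consider $\mathrm{Id}\colon(X,\|\cdot\|)\to(X,\partial)$. The same bound on the terms shows that $\omega_{\mathrm{Id}}(t)$ is finite for all $t$ and tends to $0$ as $t\to0$. By \eqref{lower}, we have $\rho_{\mathrm{Id}}(r_n)\geq2^{-n}$ and $\rho_{\mathrm{Id}}(R_n)\geq n+1$. Hence $\partial$ is uniformly and coarsely equivalent to the norm.

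Finally, fix $c>0$ and an integer $n_0\geq c$. Let $\partial_n$ be the sum of the terms of index at most $n$. The kernels $\min\{\partial_n,c\}$ are superstable by Lemma \ref{operations}. If $n\geq n_0$ and $\|x-y\|\geq R_{n_0}$, then $\min\{\partial_n(x,y),c\}=c=\min\{\partial(x,y),c\}$. On the remaining pairs, $\partial_n\to\partial$ uniformly. So $\min\{\partial,c\}$ is a uniform limit of superstable kernels, and it is superstable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Clearly (iv) implies (i) and (ii). Recall that $\overline{\rho}_f\geq\rho_f$. For a coarse embedding, the left-hand side of the inequality in (iii) is infinite and the right-hand side is finite. For a uniform embedding, the left-hand side is positive and the right-hand side is zero. So each of (i) and (ii) implies (iii). By Lemmas \ref{bump} and \ref{metric}, (iii) implies (iv).

The metric in (iv) is stable. Its restriction to any separable infinite-dimensional closed subspace of $X$ satisfies the hypotheses of Theorem \ref{ThmRaynaud}. This gives the last assertion.
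\end{proof}

The answer to Problem \ref{ProbK1} follows.

\begin{maintheorem}
An infinite-dimensional Banach space which coarsely embeds into a superstable Banach space has a subspace isomorphic to $\ell_p$, for some $p\in[1,\infty)$.
\end{maintheorem}

\begin{proof}
By Proposition \ref{agree}, such a space satisfies condition (i) of Theorem \ref{equiv}.
\end{proof}

\begin{maincorollary}
None of the spaces $T^{(p)}$, $1\leq p<\infty$, coarsely embeds into a superstable Banach space. Moreover, there is a uniformly convex space with no such embedding.
\end{maincorollary}

\begin{proof}
The spaces $T^{(p)}$ contain no isomorphic copy of any $\ell_q$, and there is an infinite-dimensional uniformly convex space with the same property (see \cite{FJ} and \cite{CS}). Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
The standing assumption in \cite[Sections 4--8]{BS} is only that $X$ has a translation-invariant \emph{stable} pseudometric $d$ coarsely equivalent to the norm. This assumption also yields a copy of $\ell_p$. Indeed, apply Lemma \ref{local} to points which do not depend on $s$. It shows that $\varphi=\min\{d(\cdot,0),c\}$ is stable, and this function takes the place of the one in Proposition \ref{invariant}. The proofs of Corollary \ref{continuous} and Lemmas \ref{bump} and \ref{metric} then go through with ``stable'' for ``superstable'', again with points independent of $s$. Theorem \ref{ThmRaynaud} applies to the resulting metric.
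\end{remark}

\section{Stable metrics on reflexive spaces.}\label{SecRefl}

The goal of this section is Theorem \ref{reflexive}. The metric is given by an explicit formula, which in general is not translation-invariant.

Let $Z$ be a Banach space with a monotone Schauder basis, and let $P_n$ be the basis projections. Put $P_0=0$, $P_\infty=\mathrm{Id}$ and $\overline{\N}=\{0,1,2,\ldots,\infty\}$. Then
\[\|P_n\|\leq1\quad\text{and}\quad P_nP_m=P_{\min\{n,m\}}\quad\text{for all }n,m\in\overline{\N}.\]
For $y\in Z$, the set $\Gamma(y)=\{P_ny\mid n\in\overline{\N}\}$ is a convergent sequence together with its limit, so it is norm compact. Define
\[e(x,y)=\min_{z\in\Gamma(y)}\|x-z\|\quad\text{and}\quad d(x,y)=\max\{e(x,y),e(y,x)\}.\]

\begin{lemma}\label{bilip}
The function $d$ is a metric on $Z$, and
\[\tfrac13\|x-y\|\leq d(x,y)\leq\|x-y\|\quad\text{for all }x,y\in Z.\]
\end{lemma}

\begin{proof}
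For $x,y,z\in Z$ and $n,m\in\overline{\N}$, we have
\[e(x,z)\leq\|x-P_nP_mz\|\leq\|x-P_ny\|+\|P_n(y-P_mz)\|\leq\|x-P_ny\|+\|y-P_mz\|.\]
Hence $e(x,z)\leq e(x,y)+e(y,z)$. So the symmetric function $d$ satisfies the triangle inequality.

The upper estimate holds because $x\in\Gamma(x)$ and $y\in\Gamma(y)$. For the lower one, let $r=d(x,y)$. Choose $n,m\in\overline{\N}$ with $\|x-P_ny\|\leq r$ and $\|y-P_mx\|\leq r$. Exchanging $x$ and $y$ if necessary, assume that $n\leq m$. Then $(\mathrm{Id}-P_m)P_n=0$, so
\[\|x-P_mx\|=\|(\mathrm{Id}-P_m)(x-P_ny)\|\leq2r.\]
It follows that $\|x-y\|\leq\|x-P_mx\|+\|P_mx-y\|\leq3r$.
\end{proof}

A continuous convex function is in general only lower semicontinuous for the weak topology. The key point is that its minimum over $\Gamma(y)$ depends continuously on $y$ under weak limits of bounded sequences. The good behavior of basis projections under weak limits, which is behind this, was already exploited in \cite{DFJP}.

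\begin{lemma}\label{weakcont}
Assume that $Z$ is reflexive, and let $\sigma\colon Z\to\R$ be convex and Lipschitz. Let $(y_j)_j$ be a bounded sequence in $Z$ with weak limit $y$ along $\cV$. Then
\[\lim_{j,\cV}\min_{\Gamma(y_j)}\sigma=\min_{\Gamma(y)}\sigma.\]
\end{lemma}

\begin{proof}
For finite $n$, the operator $P_n$ has finite rank, so $P_ny_j\to P_ny$ in norm along $\cV$. Hence the left-hand side is at most $\sigma(P_ny)$. Letting $n\to\infty$, we see that it is also at most $\sigma(y)$. This proves one inequality.

For the other, choose $n_j\in\overline{\N}$ with $\sigma(P_{n_j}y_j)=\min_{\Gamma(y_j)}\sigma$. Let $n=\lim_{j,\cV}n_j$ in the compact space $\overline{\N}$. By reflexivity, the bounded sequence $(P_{n_j}y_j)_j$ has a weak limit along $\cV$. The $k$-th coordinate of this limit equals that of $y$ if $k\leq n$, and it equals $0$ if $k>n$. So the limit is $P_ny$. Since $\sigma$ is weakly lower semicontinuous,
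\[\lim_{j,\cV}\sigma(P_{n_j}y_j)\geq\sigma(P_ny)\geq\min_{\Gamma(y)}\sigma.\qedhere\]
\end{proof}

\begin{prop}\label{dstable}
If $Z$ is reflexive, then $(Z,d)$ is stable.
\end{prop}

\begin{proof}
Let $(x_i)_i$ and $(y_j)_j$ be $d$-bounded sequences. By Lemma \ref{bilip}, they are norm bounded. Fix $\cU$ and $\cV$, let $y$ be the weak limit of $(y_j)_j$ along $\cV$, and put
\[\sigma(z)=\lim_{i,\cU}\|x_i-z\|,\qquad z\in Z.\]
The functions $z\mapsto\|x_i-z\|$ are convex and $1$-Lipschitz. Hence so is $\sigma$, and the convergence along $\cU$ is uniform on norm compact sets. In particular,
\begin{equation}\label{compact}
\lim_{i,\cU}e(x_i,v)=\min_{\Gamma(v)}\sigma\quad\text{for every }v\in Z.
\end{equation}
By \eqref{compact} and Lemma \ref{weakcont},
\[\lim_{j,\cV}\lim_{i,\cU}e(x_i,y_j)=\lim_{j,\cV}\min_{\Gamma(y_j)}\sigma=\min_{\Gamma(y)}\sigma.\]
For the other order, first apply Lemma \ref{weakcont} to each function $\|x_i-\cdot\|$, and then use \eqref{compact}. This gives
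\[\lim_{i,\cU}\lim_{j,\cV}e(x_i,y_j)=\lim_{i,\cU}e(x_i,y)=\min_{\Gamma(y)}\sigma.\]
So the two iterated limits of $e(x_i,y_j)$ agree. Exchanging the roles of the two sequences, we get the same for $e(y_j,x_i)$. Hence the same holds for their maximum $d(x_i,y_j)$.
\end{proof}

\begin{refltheorem}
Every separable reflexive Banach space is bi-Lipschitz equivalent to a stable metric space.
\end{refltheorem}

\begin{proof}
By Theorem \ref{ThmZippin}, such a space $X$ admits an isomorphic embedding $A$ into a reflexive space $Z$ with a basis. Give $Z$ the equivalent norm $\sup_n\|P_nz\|$, for which the basis is monotone. By Lemma \ref{bilip} and Proposition \ref{dstable}, $(x,y)\mapsto d(Ax,Ay)$ is a stable metric on $X$ which is bi-Lipschitz equivalent to the norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corRefl}]
One implication follows from \cite[Theorem 2.1]{Kalton}, which was recalled before Problem \ref{ProbK2}. For the other, let $f$ embed the separable metric space $M$ into a reflexive space. If $f$ is a uniform embedding, its range is separable. If $f$ is a coarse embedding, replace it by $f\circ\pi$, where $\pi$ maps $M$ into a countable dense subset and moves each point by at most $1$. This is a coarse embedding with countable range. In both cases, apply Theorem \ref{reflexive} to the closed linear span of the range.
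\end{proof}

Two cases are not settled by our results. The first lies between Theorem \ref{main} and Theorem \ref{reflexive}.

\begin{problem}
If an infinite-dimensional Banach space coarsely embeds into a stable \emph{Banach} space, must it contain some $\ell_p$?
\end{problem}

The second is the nonseparable part of Problem \ref{ProbK2}, where Zippin's theorem is not available.

\begin{problem}
Does every nonseparable reflexive Banach space admit a coarse, or a uniform, embedding into a stable metric space?
\end{problem}

\end{document}
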